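# A 2-Approximation Algorithm for Unit-Demand Capacitated Vehicle Routing, and a 2.49-Approximation for Arbitrary Demands

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Capacitated Vehicle Routing Problem (CVRP) asks for a shortest collection of routes through a depot that serve given clients, where each route carries a bounded load. Tour partitioning has given factors of $2.5$ for unit demands and $3.5$ for arbitrary demands since the 1980s. To our knowledge, later work has lowered the first number by less than $0.001$ and has left the second above $3$. We give deterministic algorithms with factor $2$ for unit or splittable demands and factor $2.49$ for arbitrary demands. For the Capacitated Minimum Spanning Tree Problem, the same method improves the factors $3$ and $4$ to $2$ and $2.5$.

Our method resembles the scheme by which Traub and Zenklusen approximated Weighted Connectivity Augmentation. We start from a structured directed solution, here a bidirected tree, and add undirected links that allow arcs to be dropped. We use only thin link sets, and we credit each link with a conservative estimate of what it saves. With these two restrictions, the tree and the links can be optimized together by weighted linear matroid parity. The resulting saving pays for the whole cost of tour partitioning. For arbitrary demands, we add a two-sided partitioning rule and a relative greedy phase.

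## 1 Introduction

Delivering goods from a depot with vehicles of limited capacity is one of the oldest problems in combinatorial optimization [DR59]. An instance of CVRP consists of a depot $r$, a nonempty set $V$ of clients, a metric $c$ on $V\cup\{r\}$, and demands $q_v\in(0,1]$ for $v\in V$. A *route* is a cycle through $r$, possibly with a single client. The task is to partition the clients into routes, each of total demand at most $1$, so that the total length is minimum. In the *unit-demand* variant, all demands equal $1/Q$ for an integer $Q$ given in the input. In the *splittable* variant, several routes may share the demand of a client. We write $\mathrm{OPT}$ for the optimal value.

All three variants contain the metric Traveling Salesman Problem (TSP) and are therefore APX-hard. The classical algorithm computes an $\alpha$-approximate TSP tour and cuts it into routes [HR85, AG87, AG90]. Its factor is $\alpha+1$ for unit or splittable demands and $\alpha+2$ in general. One can take $\alpha$ marginally below $3/2$ [KKO21].

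These bounds were first improved by Blauth, Traub, and Vygen [BTV23]. They obtained $\alpha+1-\varepsilon$ and $\alpha+2-2\varepsilon$, where $\varepsilon$ is about $1/3000$. For arbitrary demands, Friggstad, Mousavi, Rahgoshay, and Salavatipour [FMRS22] then reached $\alpha+1+\ln2+\varepsilon\approx3.194$ for every $\varepsilon>0$, and Zhao and Xiao [ZX26] refined this to about $3.18$. These are the best bounds we know of for general metrics and unrestricted capacity.

### 1.1 Our results

**Theorem 1.1.** *Unit-demand CVRP and splittable CVRP have deterministic polynomial-time $2$-approximation algorithms.*

**Theorem 1.2.** *CVRP with arbitrary unsplittable demands has a deterministic polynomial-time $2.49$-approximation algorithm.*

The Capacitated Minimum Spanning Tree Problem (CMST) has the same input. It asks for a shortest spanning tree $T$ on $V\cup\{r\}$ such that every component of $T-r$ has demand at most $1$. For general metrics, the best factors we know of are $3$ for unit demands and $4$ for arbitrary demands [AG88].

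**Theorem 1.3.** *Metric CMST has deterministic polynomial-time approximation algorithms with factor $2$ for unit demands and factor $5/2$ for arbitrary demands.*

Our method has parallels with the work of Traub and Zenklusen on connectivity augmentation [TZ23]. They improve a structured directed solution by adding undirected links and dropping arcs. Their key step is to count only the arcs that pass a simple sufficient test for being droppable. This makes the net gain tractable over a class of *thin* link sets, and a decomposition of the optimum shows that the class is rich enough. Our proof has analogous steps, with matroid parity in place of their dynamic program. Because one exact optimization suffices, Theorems 1.1 and 1.3 need no iteration. A relative greedy phase like theirs is used only to pass from $5/2$ to $2.49$ in Theorem 1.2.

### 1.2 Organization of paper

Section 2 states the main ingredients and derives Theorem 1.1 from them. They are proved in Sections 3 to 6. Sections 7 and 8 treat arbitrary demands, and Section 9 treats CMST.

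### 1.3 Further related work

The closest earlier work is [BTV23]. It shows that when the radial lower bound defined below is nearly tight, one can find a tour of length close to $\mathrm{OPT}$ by sending paths from the depot to distant clusters. Theorem 2.4 proves a linear trade-off of this kind for all instances.

Saving a path when doubling a tree is a folklore idea from path TSP. Matroid intersection has been used before to find forests that join depots to terminals [BR12]. The rule in Section 7 is a two-sided version of the tank rule of [FMRS22]. That paper also buys separate routes for large clients, using linear programming. The relative greedy method is due to Zelikovsky [Zel96]. It has recently been applied to tree augmentation [TZ21] and to Steiner Forest [GT25]. For CMST in special metrics, see [JR05].

## 2 Overview of Techniques

Let $d(v):=c(r,v)$. For a function $f$ and a set $S$, we write $f(S):=\sum_{x\in S}f(x)$. The *radial bound* is
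$$\mathrm{rad}:=\sum_{v\in V}2q_v\,d(v).$$
Cutting a tour into feasible routes costs at most $\mathrm{rad}$ when demands are unit or splittable. We will find a tour of length at most $2\,\mathrm{OPT}-\mathrm{rad}$.

### 2.1 Reduction to marked covers

We first remove the capacities from the problem.

**Definition 2.1 (marked cover).** A *marked cover* is a pair $(\mathcal C,W)$. Here $\mathcal C$ is a set of routes, of arbitrary demand, such that every client lies on exactly one of them. The set $W\subseteq V$ contains exactly one client of each route.

Section 3 proves the following two lemmas. The second is classical tour partitioning.

**Lemma 2.2.** *In each variant of CVRP, some marked cover $(\mathcal C^*,W^*)$ satisfies $c(\mathcal C^*)\le \mathrm{OPT}$ and $2d(W^*)\ge\mathrm{rad}$.*

**Lemma 2.3.** *For unit or splittable demands, a marked cover $(\mathcal C,W)$ can be turned in polynomial time into a solution of length at most $c(\mathcal C)+\mathrm{rad}$.*

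Our central statement is the following.

**Theorem 2.4.** *Given $\beta\colon V\to\mathbb Q$, one can compute in polynomial time a marked cover $(\mathcal C,W)$ such that every marked cover $(\mathcal C^*,W^*)$ satisfies*
$$c(\mathcal C)-\beta(W)\ \le\ 2c(\mathcal C^*)-2d(W^*)-\beta(W^*).$$

*Proof of Theorem 1.1.* Take $\beta=0$. Theorem 2.4 and Lemma 2.2 give $c(\mathcal C)\le2\,\mathrm{OPT}-\mathrm{rad}$. Now apply Lemma 2.3. ∎

### 2.2 Structured solutions through bidirected trees

Replace each client $v$ by two *twins* $v^+,v^-$ at its location, and let $U$ be the set of all twins. The *link* of $v$ is the zero-length edge $\{v^+,v^-\}$. For $W\subseteq V$, let $W^\pm$ be the set of twins of clients in $W$.

Let $T$ be a spanning tree on $U\cup\{r\}$. Its *branches* are the components of $T-r$. Replacing each edge of $T$ by two opposite arcs gives an Eulerian digraph $\vec T$ of length $2c(T)$. This is our directed solution.

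### 2.3 Replacing arcs by links

A closed walk through all vertices crosses every cut at least twice. In $\vec T$, the two arcs of a tree edge are responsible for its fundamental cut. A link that crosses this cut can take over from one of them. Thus a link saves one copy of the tree path between its ends.

This saving is hard to optimize, because it depends on $T$ and because the paths of different links can overlap. We therefore use only links whose ends have least common ancestor $r$, and we let only one link cross each fundamental cut.

**Definition 2.5 (thin pair).** Let $T$ be a spanning tree on $U\cup\{r\}$, and let $W\subseteq V$. The pair $(T,W)$ is *thin* if every branch of $T$ contains exactly one vertex of $W^\pm$.

In a thin pair, the tree path between $w^+$ and $w^-$ passes through $r$ for every $w\in W$. Its length is thus at least $2d(w)$. We credit the link with this amount only, which no longer depends on $T$.

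**Lemma 2.6.** *From a thin pair $(T,W)$, one can compute in polynomial time a marked cover $(\mathcal C,W)$ with $c(\mathcal C)\le 2c(T)-2d(W)$.*

### 2.4 Thin pairs and their key properties

As in [TZ23], two properties make the class useful.

**Theorem 2.7 (optimization theorem).** *Given $b\colon V\to\mathbb Q$, a thin pair minimizing $2c(T)-b(W)$ can be computed in polynomial time.*

**Theorem 2.8 (decomposition theorem).** *For every marked cover $(\mathcal C^*,W^*)$, there is a thin pair $(T^*,W^*)$ with $c(T^*)=c(\mathcal C^*)$.*

*Proof of Theorem 2.4.* Apply Theorem 2.7 with $b:=2d+\beta$, and then Lemma 2.6. With $T^*$ from Theorem 2.8, we get
$$c(\mathcal C)-\beta(W)\ \le\ 2c(T)-b(W)\ \le\ 2c(T^*)-b(W^*)\ =\ 2c(\mathcal C^*)-2d(W^*)-\beta(W^*).\qquad∎$$

### 2.5 Brief comments on the optimization theorem and on arbitrary demands

Each branch of a thin pair contains exactly one neighbor of $r$ and exactly one vertex of $W^\pm$. Each of these two conditions describes the bases of a graphic matroid. In addition, twins must be chosen together, which is a parity constraint. This leads to the proof of Theorem 2.7.

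Unsplittable demands make cutting more expensive, but one client per route can be served at a discount. The function $\beta$ lets Theorem 2.4 take this discount into account. The remaining cost of cutting is a sum of prices, one for each client. A relative greedy phase then buys separate routes whenever they cost less than the prices they remove.

## 3 Reducing to Marked Covers

*Proof of Lemma 2.2.* Fix an optimal solution, and let $x_{R,v}$ be the amount that route $R$ delivers to client $v$. Then $\sum_vx_{R,v}\le1$ and $\sum_Rx_{R,v}=q_v\le1$. So $x$ is a fractional matching between routes and the clients they visit. Give the edge $\{R,v\}$ weight $2d(v)$, so that $x$ has weight $\mathrm{rad}$. The bipartite matching polytope is integral, and hence some matching has weight at least $\mathrm{rad}$.

Assign each matched client to its matched route and mark it. Assign every other client to any route that visits it. Shortcut each route to its assigned clients and discard empty routes. Finally, mark an arbitrary client on each route that has no mark yet. ∎

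*Proof of Lemma 2.3.* Consider a route $r,v_1,\dots,v_m,r$ of $\mathcal C$. To *cut* it at a client $v$ means to insert a trip from $v$ to $r$ and back. This costs $2d(v)$.

For unit demands, choose $j\in\{0,\dots,Q-1\}$ uniformly at random, and cut at every $v_i$ with $i\equiv j\pmod Q$. Let each such client be served by the piece that ends there.

For splittable demands, represent $v_1,\dots,v_m$ by consecutive intervals of lengths $q_{v_1},\dots,q_{v_m}$ on the real line. Choose $\xi\in[0,1)$ uniformly at random. Cut at every client whose interval contains a point of $\xi+\mathbb Z$, and divide its demand at that point.

In both cases each piece has load at most $1$, and we cut at $v$ with probability $q_v$. Summed over all routes, the expected extra length is $\mathrm{rad}$. For each route there are only $O(m)$ distinct sets of cuts, so we can choose the cheapest. ∎

## 4 Dropping Arcs from Bidirected Trees

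Let $(T,W)$ be a thin pair. For $w\in W$, let $\mathrm{Drop}(w)$ be the arc set of the directed $w^+$-$w^-$ path in $\vec T$.

*Proof of Lemma 2.6.* Fix $w\in W$. By thinness, $w^+$ and $w^-$ lie in different branches. Let $T_w$ consist of these two branches and their two edges to $r$. The path $\mathrm{Drop}(w)$ lies in $\vec T_w$ and visits $r$. By the triangle inequality,
$$c(\mathrm{Drop}(w))\ge 2d(w).$$

Remove $\mathrm{Drop}(w)$ from $\vec T_w$, and add the link of $w$, directed from $w^+$ to $w^-$. We have replaced a directed path by an arc with the same ends, so every vertex still has equal in-degree and out-degree. Every edge of $T_w$ keeps at least one arc, so the digraph is still connected. It therefore has an Euler tour, whose length is at most $2c(T_w)-2d(w)$. Shortcut this tour to a route $C_w$ through the clients $v$ with $v^+\in T_w$. The client $w$ is one of them.

Every branch belongs to exactly one tree $T_w$. Hence the trees $T_w$ partition the edges of $T$, and the routes $C_w$ partition the clients. Summing over $w\in W$ gives the bound. ∎

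## 5 Proving the Decomposition Theorem

*Proof of Theorem 2.8.* Consider a route $r,v_1,\dots,v_m,r$ of $\mathcal C^*$ with marked client $v_j$. The cycle
$$r,\ v_1^+,\ v_1^-,\ \dots,\ v_m^+,\ v_m^-,\ r$$
has the same length. Deleting the zero-length edge $\{v_j^+,v_j^-\}$ leaves two paths that start at $r$. One ends at $v_j^+$ and the other at $v_j^-$.

Let $T^*$ be the union of these paths over all routes. It is a spanning tree on $U\cup\{r\}$ of length $c(\mathcal C^*)$. Each branch contains exactly one twin of a marked client, namely its last vertex. ∎

## 6 Finding Thin Pairs via Matroid Parity

Consider a matrix whose columns are partitioned into pairs, called *lines*. A *parity base* is a set of lines whose columns form a basis of the column space. We use the following result.

**Theorem 6.1 (Iwata and Kobayashi [IK22]).** *Given a matrix over $\mathbb F_2$, a partition of its columns into lines, and a rational weight for each line, one can find a parity base of minimum weight, or decide that none exists, in deterministic polynomial time.*

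All parity bases have the same number of lines, so negative weights cause no difficulty.

Let $e_u\in\mathbb F_2^U$ be the unit vector of $u\in U$.

**Lemma 6.2.** *Let $F$ be a set of edges on $U$, and let $A$ be a multiset of vertices of $U$. The vectors $e_u+e_v$ for $\{u,v\}\in F$, together with the vectors $e_a$ for $a\in A$, form a basis of $\mathbb F_2^U$ if and only if $(U,F)$ is a forest with exactly one element of $A$ in each component.*

*Proof.* Consider the multigraph on $U\cup\{r\}$ whose edges are those of $F$ and one edge $\{r,a\}$ for each $a\in A$. The given vectors are the columns of its incidence matrix with the row of $r$ deleted. They form a basis exactly if this multigraph is a spanning tree. ∎

*Proof of Theorem 2.7.* We work in $\mathbb F_2^U\times\mathbb F_2^U$ and use three kinds of lines.

| Kind | One for each | Columns | Weight |
|---|---|---|---|
| edge line | $\{u,v\}\in\binom U2$ | $(e_u+e_v,\,0)$ and $(0,\,e_u+e_v)$ | $2c(u,v)$ |
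| root line | $\{u,v\}\in\binom U2$ | $(e_u,\,0)$ and $(e_v,\,0)$ | $2d(u)+2d(v)$ |
| link line | $w\in V$ | $(0,\,e_{w^+})$ and $(0,\,e_{w^-})$ | $-b(w)$ |

These columns span the whole space. Given a set of lines, let $F$ be the edges of its edge lines, let $A$ be the multiset of vertices of its root lines, and let $W$ be the clients of its link lines. The weight of the set is
$$2c(F)+2d(A)-b(W).\tag{1}$$

Every column lies in one of the two factors of the space. By Lemma 6.2, the set is therefore a parity base if and only if $(U,F)$ is a forest in which every component contains

1. exactly one element of $A$, and
2. exactly one element of $W^\pm$.

In that case $T:=F\cup\{\{r,a\}:a\in A\}$ is a spanning tree whose branches are the components of $(U,F)$. So $(T,W)$ is thin, and (1) equals $2c(T)-b(W)$.

Conversely, let $(T,W)$ be a thin pair. Let $F$ be the edge set of $T-r$, and let $A$ be the set of neighbors of $r$. There are $2|W|$ branches, so $|A|$ is even, and we can split $A$ arbitrarily into root lines. Together with the edge lines of $F$ and the link lines of $W$, they form a parity base of weight $2c(T)-b(W)$.

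Thin pairs exist by Theorem 2.8. The matrix has $4|V|$ rows and $O(|V|^2)$ columns, so Theorem 6.1 completes the proof. ∎

This also completes the proofs of Theorems 2.4 and 1.1.

## 7 Cutting Routes without Splitting Demands

Fix $\delta\in(1/4,1/3]$ and let $s:=1-\delta$. Writing $(x)_+:=\max\{x,0\}$, we define for $q\in[0,1]$
$$\varphi(q):=\min\Big\{1,\frac{q+(q-\delta)_+}{s}\Big\},\qquad \psi(q):=\min\Big\{1,\frac{2(q-\delta)_+}{s}\Big\}.$$
The function $\varphi$ will price unmarked clients, and $\psi$ will price marked ones. The discount $g:=\varphi-\psi$ is nonnegative and satisfies
$$g(q)=\frac\delta s\quad\text{for }\delta<q\le\tfrac12,\qquad\qquad g(q)=\frac{(1+\delta-2q)_+}{s}\quad\text{for }q\ge\tfrac12.\tag{2}$$
In particular, $g$ is nonincreasing and at most $1/2$ on $(\delta,1]$.

As in [FMRS22], each vehicle keeps capacity $\delta$ in reserve for a client that straddles a cut. We always move such clients away from the marked client. This leaves one reserve free for the marked client itself.

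**Lemma 7.1.** *Let $C$ be a route with marked client $w$, and allow demands in $[0,1]$. In polynomial time, one can serve the clients of $C$ without splitting by feasible routes of total length at most*
$$c(C)+2d(w)\psi(q_w)+\sum_{v\in C,\ v\ne w}2d(v)\varphi(q_v).$$

*Proof.* Call $\psi(q_w)$ the *rate* of $w$, and $\varphi(q_v)$ the rate of any other client $v$. Give every client of rate $1$ a route of its own, which its term in the bound pays for. From now on, treat its demand as $0$. We may thus assume that all rates are below $1$.

Represent the clients by consecutive intervals on the real line, in their order along $C$. The interval of $v\neq w$ has length $q_v$, and the interval of $w$ has length $(q_w-\delta)_+$. All these lengths are below $s$. Choose $\xi\in[0,s)$ uniformly at random, and consider the grid $\xi+s\mathbb Z$. Almost surely, no grid point is an endpoint of an interval. Call a client *hit* if its interval contains a grid point.

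Cut $C$ at every hit client. Each resulting piece corresponds to one cell of the grid. It visits the clients whose intervals lie in this cell, as well as the hit clients at its ends. Assign the clients as follows.

- A client that is not hit goes to the piece of its cell.
- If $v\ne w$ is hit, the grid point divides its interval into two parts. The *inner part* is the one on the side of $w$. If it has length at most $\delta$, then $v$ goes to the piece whose cell contains the other part. Otherwise $v$ gets a route of its own.
- If $w$ is hit, it gets a route of its own.

We claim that each piece has load at most $s+\delta=1$. The parts of intervals inside its cell account for at most $s$.

If $w$ is assigned to the piece, then $w$ adds at most $\delta$ beyond the length of its interval. The hit clients at the ends of this piece have their inner parts in its cell, so they are assigned elsewhere. Any other piece can receive only the hit client at the end facing $w$, and this client adds at most $\delta$. This proves the claim.

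A client $v\ne w$ is hit with probability $q_v/s$, and it gets its own route with probability $(q_v-\delta)_+/s$. For $w$, both probabilities equal $(q_w-\delta)_+/s$. Each of these events costs twice the distance from the client to $r$. Hence the expected length is the stated bound.

The outcome changes at only $O(|C|)$ values of $\xi$, so we can choose the best one. Finally, we shortcut every piece to the clients it serves. ∎

## 8 The Relative Greedy Algorithm

Call a client *big* if its demand exceeds $\delta$. A *component* is a nonempty set $K$ of big clients with total demand at most $1$. It has at most three elements, so we can list all components. Let $\operatorname{cost}(K)$ be the length of a shortest route through $K$.

> **Algorithm 1**, with parameters $\delta\in(1/4,1/3]$ and $\lambda\in[2/3,1]$.
>
> 1. Compute $(\mathcal C,W)$ by Theorem 2.4 with $\beta(v):=2\lambda\,d(v)\,g(q_v)$.
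> 2. Let $p(v):=2d(v)\psi(q_v)$ for $v\in W$, and $p(v):=2d(v)\varphi(q_v)$ otherwise. Set $X:=V$.
> 3. While some component $K\subseteq X$ has $\operatorname{cost}(K)<p(K)$, choose one such component minimizing $\operatorname{cost}(K)/p(K)$, buy its route, and set $X:=X\setminus K$.
> 4. Set the demands outside $X$ to zero. Serve $X$ by applying Lemma 7.1 to each route of $\mathcal C$ and skipping the clients outside $X$.

The algorithm runs in polynomial time. Let $B$ be the length bought in Step 3 plus the final value of $p(X)$. By Lemma 7.1, the output has length at most $c(\mathcal C)+B$.

### 8.1 The greedy phase

**Lemma 8.1.** *If $K_1,\dots,K_m$ are pairwise disjoint components, then*
$$B\ \le\ \sum_{i=1}^m\Big(\ln\tfrac1\lambda\cdot\operatorname{cost}(K_i)+\lambda\, p(K_i)\Big)+p\Big(V\setminus\bigcup_iK_i\Big).$$

*Proof.* When $K$ is bought, charge each $v\in K$ the amount $p(v)\operatorname{cost}(K)/p(K)$. At the end, charge $p(v)$ to each $v\in X$. The charges sum to $B$, and no client $v$ is charged more than $p(v)$.

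Fix $i$, let $a:=\operatorname{cost}(K_i)$, and consider an iteration in which $y:=p(K_i\cap X)>0$. The set $K_i\cap X$ is a component of cost at most $a$. So the chosen ratio is at most $\min\{1,a/y\}$, which is nonincreasing in $y$. When the loop ends, we have $p(K_i\cap X)\le a$. The total charge of $K_i$ is therefore at most
$$\int_0^{p(K_i)}\min\{1,a/y\}\,dy\ \le\ \lambda\,p(K_i)+\int_0^\infty\big(\min\{1,a/y\}-\lambda\big)_+\,dy\ =\ \lambda\,p(K_i)+a\ln\tfrac1\lambda .\qquad∎$$

### 8.2 Charging to optimal routes

For $\gamma\in(\delta,1]$, let
$$f(\gamma):=\max\Big\{1,\ \frac{\varphi(\gamma)}{1+\lambda g(\gamma)}+\frac{1-\gamma}{s}\Big\}.$$
For a feasible route $R$, define
$$\sigma(R):=\begin{cases}1/s&\text{if $R$ has no big client,}\\[2pt] f(\gamma)&\text{if $R$ has exactly one big client, of demand $\gamma$,}\\[2pt] \ln\frac1\lambda+\lambda\,\frac{2-3\delta}{s}&\text{if $R$ has at least two big clients.}\end{cases}$$

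**Lemma 8.2.** *Let $\mathcal R$ be an optimal solution. The output of Algorithm 1 has length at most $\sum_{R\in\mathcal R}(1+\sigma(R))\,c(R)$.*

*Proof.* For each $R\in\mathcal R$ with at least two big clients, these clients form a component of cost at most $c(R)$. Set $\theta_R:=\ln(1/\lambda)$ for such routes, and $\lambda_v:=\lambda$ for their big clients. In all other cases, set $\theta_R:=0$ and $\lambda_v:=1$. By Lemma 8.1, and because $\lambda_v\ge\lambda$ and $g\ge0$,
$$B\ \le\ \sum_R\theta_R\,c(R)+\sum_v\lambda_v\,p(v)\ \le\ \sum_R\theta_R\,c(R)+\sum_v2d(v)\lambda_v\varphi(q_v)-\beta(W).$$

Apply Theorem 2.4 with $\mathcal C^*=\mathcal R$, marking on each route a client that maximizes $2d+\beta$. This gives
$$c(\mathcal C)+B\ \le\ \sum_R\big((2+\theta_R)\,c(R)+E(R)\big),$$
where
$$E(R):=\sum_{v\in R}2d(v)\lambda_v\varphi(q_v)-\max_{w\in R}\,2d(w)\big(1+\lambda g(q_w)\big).$$

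Fix $R$, and let $D:=2\max_{v\in R}d(v)$, so that $D\le c(R)$. Since $\delta\le 1/3$ and $\lambda\ge 2/3$, we have $\lambda(2-3\delta)/s\ge1$. Thus $\sigma(R)-\theta_R\ge1$ in all three cases, and it suffices to show
$$E(R)\ \le\ (\sigma(R)-\theta_R-1)\,D.\tag{3}$$
This is trivial if $D=0$, so assume $D>0$. If $R$ has no big client, then $E(R)\le D/s-D$, which is (3).

Otherwise, let $\gamma$ be the largest demand on $R$, and let $t$ be the total demand of its big clients. Set
$$h:=\lambda g(\gamma),\qquad P:=\sum_{v\in R\text{ big}}\lambda_v\varphi(q_v),\qquad x:=\frac1D\max_{v\in R\text{ big}}2d(v).$$
In the maximum defining $E(R)$, we may take $w$ to be the farthest client or the farthest big client. As $g$ is nonincreasing on $(\delta,1]$, we get
$$E(R)/D\ \le\ xP+\frac{1-t}{s}-\max\{1,(1+h)x\}.$$
The right-hand side is nondecreasing in $x$ up to $x=1/(1+h)$, and it is affine from there to $x=1$. Hence
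$$E(R)/D+1\ \le\ \max\Big\{\frac{P}{1+h},\ P-h\Big\}+\frac{1-t}{s}.\tag{4}$$

*One big client.* Here $t=\gamma$ and $P=\varphi(\gamma)\le1$, so $P-h\le P/(1+h)$. The right-hand side of (4) is thus at most $f(\gamma)$.

*At least two big clients.* The largest client contributes $\lambda\psi(\gamma)\le\lambda(2\gamma-2\delta)/s$ to $P-h$. Every other big client $v$ contributes at most $\lambda(2q_v-\delta)/s$. Therefore
$$P-h\ \le\ u(t):=\lambda\,\frac{2t-3\delta}{s},$$
and the right-hand side of (4) is at most
$$\max\Big\{\frac{u(t)+h}{1+h},\ u(t)\Big\}+\frac{1-t}{s}.$$
This expression is nondecreasing in $t$, because $1+h\le1+\lambda/2\le2\lambda$. At $t=1$ it equals $u(1)$, because $u(1)\ge1$. Since $u(1)=\sigma(R)-\theta_R$, inequality (3) follows. ∎

### 8.3 Choosing the parameters

By (2), the function $f$ is nondecreasing on $(\delta,\frac12]$ and convex on $[\frac12,\frac{1+\delta}2]$. On $[\frac{1+\delta}2,1]$ it is affine and decreases from $3/2$ to $1$. The point at which it reaches $3/2$ depends on $\delta$, so we try two values of $\delta$.

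*Proof of Theorem 1.2.* Run Algorithm 1 with $(\delta,\lambda)=(\frac13,1)$ and with $(\delta,\lambda)=(\frac3{10},\frac34)$, and return the shorter solution. We use subscripts $1$ and $2$ for the two runs. By averaging the two bounds of Lemma 8.2, it suffices to show that every feasible route satisfies
$$\sigma_1(R)+\sigma_2(R)\le2.98.\tag{5}$$

In the first run, $1/s=(2-3\delta)/s=3/2$ and $f_1(\frac12)=\frac{17}{12}$. Hence $\sigma_1(R)\le3/2$ for every $R$. In particular, this run alone is a $5/2$-approximation.

In the second run,
$$\frac1s=\frac{10}{7}<1.43,\qquad \ln\frac43+\frac34\cdot\frac{11}{7}<1.47,\qquad f_2\big(\tfrac12\big)=\frac{28}{37}+\frac57<1.48.$$
So (5) holds unless $R$ has exactly one client of demand above $3/10$, and this demand $\gamma$ exceeds $1/2$.

In that case $\sigma_1(R)+\sigma_2(R)=f_1(\gamma)+f_2(\gamma)$. This sum is convex on $[\frac12,\frac{13}{20}]$ and on $[\frac{13}{20},\frac23]$, and it decreases on $[\frac23,1]$. It remains to check three points.

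| $\gamma$ | $f_1(\gamma)$ | $f_2(\gamma)$ | Sum |
|---|---|---|---|
| $1/2$ | $17/12$ | $28/37+5/7$ | $<2.888$ |
| $13/20$ | $20/21+21/40$ | $3/2$ | $<2.978$ |
| $2/3$ | $3/2$ | $31/21$ | $<2.977$ |

This proves (5). ∎

## 9 Capacitated Spanning Trees

For CMST, we replace routes by paths that start at $r$. Twins are no longer needed.

*Proof of Theorem 1.3.* Consider the pairs $(T,W)$ in which $T$ is a spanning tree on $V\cup\{r\}$ and every branch contains exactly one client of $W$.

*Optimization.* We can minimize $2c(T)-b(W)$ over these pairs as in Section 6, with $V$ in place of $U$. Keep the edge lines. Replace the root lines and link lines by one line $\{(e_a,0),(0,e_w)\}$ of weight $2d(a)-b(w)$ for each $(a,w)\in V\times V$. By Lemma 6.2, every parity base yields such a pair, and its weight is $2c(T)-b(W)$. Conversely, every such pair arises in this way, by matching the neighbors of $r$ arbitrarily to $W$.

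*Dropping arcs.* For each $w\in W$, take the branch of $w$ together with its edge to $r$. Bidirect it and drop the directed $w$-$r$ path. The remaining arcs form an Euler trail from $r$ to $w$, which we shortcut to a path with marked client $w$. The resulting set $\mathcal P$ of paths partitions $V$ and has length at most $2c(T)-d(W)$.

An optimal CMST solution, together with any set $W^*$ containing one client of each branch, is itself such a pair. Taking $b=d+\beta$, we thus obtain
$$c(\mathcal P)-\beta(W)\ \le\ 2\,\mathrm{OPT}-d(W^*)-\beta(W^*).\tag{6}$$

*Cutting.* To cut a path at $v$, we end the current piece at $v$ and begin the next piece with the edge $\{r,v\}$. This costs $d(v)$, and so does serving $v$ alone. If all pieces have load at most $1$, then shortcutting each to its assigned clients yields a feasible tree.

For unit demands, take $\beta=0$, and let $W^*$ consist of a farthest client from each optimal branch. Cutting as in Lemma 2.3 costs at most $d(V)/Q\le d(W^*)$. By (6), the total length is at most $2\,\mathrm{OPT}$.

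For arbitrary demands, the proof of Lemma 7.1 applies to paths with $d$ in place of $2d$. Run Algorithm 1 with this replacement, with $(\delta,\lambda)=(\frac13,1)$, and without Step 3. Then $B=p(V)$, so Lemma 8.1 holds trivially. Repeat the proof of Lemma 8.2, using (6) instead of Theorem 2.4, and let $R$ range over the optimal branches together with their edges to $r$. Since every $\theta_R$ is zero, that proof needs only that $R$ has demand at most $1$ and that $D:=\max_{v\in R}d(v)\le c(R)$. Both conditions hold. As $\sigma_1\le3/2$, the resulting tree has length at most $\frac52\,\mathrm{OPT}$. ∎
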